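\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newenvironment{proof}[1][Proof]{\begin{trivlist}\item[]{\it
#1.}}{\hfill$\square$\end{trivlist}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Cone}{Cone}
\def\gl{{\mathrm{Gl}}}
\def\modv{{\mathrm{mod}}}
\def\orb{{\mathcal{O}}}
\def\corb{{\overline{\mathcal{O}}}}
\def\cC{{\mathcal{C}}}
\def\cE{{\mathcal{E}}}
\def\cF{{\mathcal{F}}}
\def\cG{{\mathcal{G}}}
\def\cH{{\mathcal{H}}}
\def\cJ{{\mathcal{J}}}
\def\cK{{\mathcal{K}}}
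\def\fm{{\mathfrak{m}}}
\def\fa{{\mathfrak{a}}}
\def\PP{{\mathbb{P}}}

\begin{document}
\title{Singularities of orbit closures determine\\ the representation type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every wild finite dimensional algebra is controlled wild, and its orbit closures exhibit all the singularities that occur in orbit closures over any algebra. A finite dimensional algebra is representation-finite if and only if all its orbit closures are unibranch. It is tame if and only if none of its orbit closures has the singularity of five coordinate axes.
\end{abstract}

\section{Introduction}

Let $A$ be a finite dimensional algebra over an algebraically closed field $k$ of any characteristic. Modules are finite dimensional unless we say otherwise. We write $[M,N]:=\dim\Hom_A(M,N)$, and denote by $M^*$ the $k$-dual of $M$ and by $\tau$ the Auslander--Reiten translation. Once generators of $A$ are fixed, the module structures on $k^d$ form a closed subvariety $\modv(A,d)$ in a space of tuples of matrices. The group $\gl_d$ acts by conjugation, and the modules isomorphic to $M$ form an orbit $\orb_M$. Two pointed varieties have the same {\it type of singularity} if both receive a smooth morphism from a third pointed variety. A type of singularity {\it occurs over} $A$ if it is the type of some orbit closure $\corb_M$ at one of its points. When $A$ is given by a quiver with relations, the representation spaces of the quiver yield the same types \cite{bongartz91}. A variety is {\it unibranch} if its normalization map is bijective.

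The algebra $A$ is {\it tame} if in each dimension almost all indecomposable modules lie in finitely many families over open subsets of the affine line. This includes the representation-finite algebras. It is {\it wild} if there is an $A$-$k\langle x,y\rangle$-bimodule, free of finite rank over $k\langle x,y\rangle$, whose tensor functor preserves indecomposability and non-isomorphy. By Drozd's theorem \cite{drozd}, exactly one of these two cases holds.

It is a long-standing aim to recognize the representation type from singularities. For path algebras this was achieved by Skowro\'nski and Weyman \cite{skowronski-weyman} using rings of semi-invariants, and by Domokos \cite{domokos}, who proved that tameness of a quiver is equivalent to smoothness of all its moduli spaces. Weyman conjectured a similar criterion for algebras (see \cite{carroll-chindris1}), and it holds for quasi-tilted algebras \cite{bobinski}. However, moduli spaces of semistable modules cannot detect wildness in general. They are points for every local algebra, and there are counterexamples without oriented cycles as well \cite{carroll-chindris2}. We show that orbit closures detect both boundaries, with no assumption on $A$.

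Zwara proved that orbit closures over representation-finite algebras are unibranch \cite{zwara-unibranch}, and found one over the Kronecker quiver that is not \cite{zwara-kronecker}. Chindris transported this example to all representation-infinite quivers without oriented cycles \cite{chindris07}, and then to connected representation-infinite algebras with a preprojective component \cite{chindris11}. Theorem~\ref{thm:finite} says that every representation-infinite algebra has an orbit closure that is not unibranch.

Theorem~\ref{thm:main} separates tame from wild. Over a wild algebra every type of singularity occurs that occurs over any algebra at all. Over a tame algebra one of these types never occurs, namely the union of the coordinate axes in $k^5$.

The wild half rests on Theorem~\ref{thm:embedding}, which embeds any module category into that of a given wild algebra with complete control of the additional homomorphisms. In particular, it proves the conjecture that wild algebras are {\it controlled wild} in the sense of Ringel and Han (see \cite{han}, \cite{ringel}). A proof of this conjecture was announced by Drozd in 2007, but we know of no published one.

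Section~\ref{sec:wild} treats wild algebras, Section~\ref{sec:finite} representation-finite algebras, and Section~\ref{sec:tame} tame algebras. The first two use the same device: we extend a one-parameter family of modules to a complete curve and take global sections of its large twists. This passage from sheaves to modules is familiar from \cite{alvarez-king}.


\section{Embedding module categories into wild ones}\label{sec:wild}

A {\it family} over a variety $S$ is a vector bundle $\cE$ on $S$ with an action of $A$. Its fibres $\cE_s$ are $A$-modules, and a module is a family over a point. A tangent vector at $s$ determines its {\it Kodaira--Spencer class} in $\Ext^1(\cE_s,\cE_s)$. Yoneda products are written like compositions. If $\cE'$ is a family over $S'$, then $\cC(\cE,\cE'):=\cE'^{\vee}\otimes_A\cE$ is a coherent sheaf on $S\times S'$. For affine $S,S'$ and arbitrary modules $V,V'$ over their coordinate rings, adjunction gives
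\begin{equation}\label{eq:hom}
\Hom_A(\cE\otimes V,\cE'\otimes V')=\Hom_{k[S\times S']}\bigl(\cC(\cE,\cE'),\Hom_k(V,V')\bigr).
\end{equation}
We shall use the following facts and their duals.

\begin{itemize}
\item[(F1)] The number $[\cE_s,\cE'_{s'}]$ is the fibre dimension of $\cC(\cE,\cE')$, so it is upper semicontinuous. Where it is locally constant, this sheaf is locally free, and every homomorphism $\cE_s\to\cE'_{s'}$ extends to a neighbourhood. In particular, if $[Y,\cE_s]$ is locally constant at $s$, then $\xi f=0$ for all $f:Y\to\cE_s$ and all Kodaira--Spencer classes $\xi$.

\item[(F2)] Let $S$ be irreducible, $O$ a local ring of $S$ (possibly $k(S)$), and $Z$ an indecomposable module. Suppose that $\cC(Z,\cE)$ and $\cC(\cE,Z)$ are free over $O$, and that $Z\otimes k(S)$ is not a summand of the generic fibre of $\cE$. Then for any $O$-module $V$, all composites $Z\to\cE\otimes V\to Z$ lie in $\rad\End Z$. Indeed, by (\ref{eq:hom}) they are sums of maps obtained from composites $Z\otimes O\to\cE\otimes O\to Z\otimes O$ by applying $k$-linear forms on $O$. The latter composites lie in $(\rad\End Z)\otimes O$.

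\item[(F3)] (See Chapters IV and V of \cite{ars}.) There is a natural isomorphism between $\Ext^1(\tau^{-1}Y',Y)$ and $\overline{\Hom}(Y,Y')^*$, where the bar means that maps through injective modules are factored out. If $U$ is indecomposable and $0\neq\xi\in\Ext^1(U,Y)$, then $\phi\xi$ is almost split for some $\phi:Y\to\tau U$. If moreover $\tau U\cong U$, then the classes $\xi\in\Ext^1(U,U)$ with $\xi\cdot\rad\End U=0$ form a line, whose non-zero elements are the almost split sequences.
\end{itemize}

Call a family $\cE$ over a smooth irreducible variety $S$ of positive dimension {\it almost Schur} if
\begin{itemize}
\item[(a)] its Kodaira--Spencer map is injective at every point;
\item[(b)] there is an $h$ with $[\cE_s,\cE_s]=h+1$ and $[\cE_s,\cE_{s'}]\geq h$ for all $s,s'\in S$;
\item[(c)] its generic fibre has no non-zero summand of the form $Z\otimes k(S)$.
\end{itemize}
Evaluation defines a surjection $\varepsilon$ from $\cC(\cE,\cE)$ onto the structure sheaf of the diagonal.

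\begin{proposition}\label{prop:local}
Let $\cE$ be an almost Schur family over $S$.

(i) Along the diagonal, $\varepsilon$ restricts to an isomorphism on the torsion subsheaf of $\cC(\cE,\cE)$, and $\ker\varepsilon$ is locally free of rank $h$.

(ii) Let $(O,\fm)$ be the local ring of a point $s\in S$, and put $FV:=\cE\otimes V$ for $O$-modules $V$ of finite length. Then $F$ is faithful and exact, and
$$\Hom_A(FV,FV')=F\Hom_O(V,V')\oplus\cJ(V,V'),$$
where $\dim\cJ(V,V')=h\dim V\dim V'$. The spaces $\cJ(V,V')$ form an ideal consisting of radical maps. Their elements lift along $F\pi$ for every surjection $\pi:V''\to V'$.
\end{proposition}

\begin{proof}
(i) Let $R$ be the local ring of $S\times S$ at $(s,s)$, and $I\subset R$ the ideal of the diagonal. By (b), the stalk of $\cC(\cE,\cE)$ is $R^{h+1}/\cK$, where $\cK\subseteq IR^{h+1}$ has rank at most one. Since $R$ is factorial, $\cK=\fa w$ for an ideal $\fa$ and a vector $w=(w_0,\ldots,w_h)$ whose entries have no common factor. Choose the basis so that $\varepsilon$ is the coordinate with index $0$, taken modulo $I$.

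The identity of $\cE_s$ extends along a tangent vector $(0,v)$ of $S\times S$ exactly when $\fa w_0$ vanishes on this vector. By (a) this happens only for $v=0$. So $\fa w_0=I$ by Nakayama's lemma. Now $Iw_j=w_0\fa w_j\subseteq w_0I$, hence $w_j/w_0$ is integral over $R$ and lies in $R$. Therefore $w_0$ is a unit and $\fa=I$, which proves (i).

(ii) Under (\ref{eq:hom}), the maps $Fg$ correspond to the homomorphisms that factor through $\varepsilon$. Let $\cJ(V,V')$ correspond to those vanishing on the torsion. By (i) we get the direct sum, and a natural isomorphism $\cJ(V,V')\cong\Hom_k(V,V')^h$. Thus $\cJ$ is exact in both variables, which gives the lifting property.

A non-zero $g:V\to V'$ does not lift along a surjection $(O/\fm^n)^r\to V'$ with $n$ large. So the lifting property characterizes $\cJ(V,V')$. Dually, $\cJ(V,V')$ consists of the maps that extend along $F\iota$ for all injections $\iota:V\to V''$. Hence $\cJ$ is an ideal.

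If $\cJ$ contained a non-radical map, it would contain the projection of some $FV$ onto an indecomposable summand $Z$. Then $\Hom_A(Z,F-)$ and $\Hom_A(F-,Z)$ would be exact. By (\ref{eq:hom}), both $\cC(Z,\cE)$ and $\cC(\cE,Z)$ would be free over $O$, contradicting (c) and (F2).
\end{proof}

Write $\Hom_A(M,N)_C$ for the space of maps that factor through a direct sum of copies of a module $C$.

\begin{theorem}\label{thm:embedding}
Let $A$ be wild, and let $B$ be a finitely generated algebra. There exist a faithful exact $k$-linear functor $\Phi$ from $B$-modules to $A$-modules, an $A$-module $C$ and an integer $b$, such that for all $B$-modules $U,U'$ we have
$$\Hom_A(\Phi U,\Phi U')=\Phi\Hom_B(U,U')\oplus\Hom_A(\Phi U,\Phi U')_C,$$
where the second summand consists of radical maps and has dimension $b\dim U\dim U'$.
\end{theorem}

For $B=k\langle x,y\rangle$, and without the dimension formula, this says that $A$ is controlled wild, with control class generated by a single module. By Proposition~\ref{prop:local}, the task is to find almost Schur families over varieties of large dimension. This takes four lemmas.

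Call an almost Schur family over a curve {\it tubular} if $\tau\cE_p\cong\cE_p$ for all $p$. We say that the modules $\cE/\fm_p^n\cE$ with $n\geq1$ {\it belong to} $\cE$. For fixed $n$ they form a family over the curve.

\begin{lemma}\label{lemma:tube}
If $\cE$ is tubular and $U$ is an indecomposable module not belonging to $\cE$, then $[U,\cE_p]$ and $[\cE_p,U]$ do not depend on $p$.
\end{lemma}

\begin{proof}
Fix $p$ and put $E_n:=\cE/\fm_p^n\cE$. These modules are indecomposable by Proposition~\ref{prop:local}. Applying $F$ to the almost split sequences over the discrete valuation ring at $p$, we get non-split exact sequences
$$\eta_n:\quad 0\to E_n\to E_{n-1}\oplus E_{n+1}\to E_n\to 0\qquad(n\geq1).$$
By Proposition~\ref{prop:local}, every radical endomorphism of $E_n$ lifts to the middle term. So by (F3), $\eta_n$ is almost split as soon as $\tau E_n\cong E_n$.

This condition holds for $n=1$. If it holds up to $n$, then there is an irreducible map $E_n\to E_{n+1}$, hence an irreducible map $\tau E_{n+1}\to E_n$. Thus $\tau E_{n+1}$ is $E_{n-1}$ or $E_{n+1}$. The first case is excluded, since $\tau$ is injective on non-projective indecomposables.

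So all $\eta_n$ are almost split, and $[U,E_n]=n[U,E_1]$ for all $n$. By (\ref{eq:hom}) this means that $\cC(U,\cE)$ is free at $p$. The same argument applies to $\cC(\cE,U)$.
\end{proof}

\begin{lemma}\label{lemma:curve}
If $A$ is wild, then there is an almost Schur family $\cE$ over an affine curve, whose fibres are pairwise non-isomorphic indecomposables of some dimension $d$, such that

(i) $[Y,\cE_p]$ and $[\cE_p,Y]$ do not depend on $p$ whenever $\dim Y<d$;

(ii) $\dim\tau^{-1}\cE_p\neq d$ for infinitely many $p$.
\end{lemma}

\begin{proof}
Call $d$ {\it good} if almost all indecomposables of dimension $d$ belong to finitely many tubular families. A wild algebra has a two-parameter family of pairwise non-isomorphic indecomposables, so there is a least $d$ that is not good. Fix finitely many tubular families accounting for the dimensions below $d$. The indecomposables in $\modv(A,d)$ that belong to none of them form a constructible set. By Lemma~\ref{lemma:tube}, the modules $Y$ with $\dim Y<d$ define only finitely many functions $[Y,-]$ and $[-,Y]$ on this set.

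Partition the set into finitely many smooth irreducible $\gl_d$-stable subvarieties $W$, on each of which these functions and $U\mapsto[U,U]$ are constant. By Rosenlicht's theorem, and since a field is separable over the fixed field of a group of automorphisms, we may arrange that each $W$ has a geometric quotient $W\to\overline W$ that is a smooth morphism.

A radical endomorphism of $U\in W$ factors through a module of dimension less than $d$. By (F1) it extends to maps $U\to U'$ for $U'\in W$ near $U$, and it annihilates the Kodaira--Spencer classes of $W$. Hence
\begin{equation}\label{eq:jump}
[U,U']\geq[U,U]-1\qquad\mbox{for all }U,U'\in W.
\end{equation}
The Kodaira--Spencer classes at $U$ form a space of dimension $\dim\overline W$. So by (F3), $\tau U\not\cong U$ if $\dim\overline W\geq2$.

Next we show that the quotient map has a section over a dense open subset of any irreducible curve in $\overline W$. Let $K$ be the function field of the curve. Its generic point lifts to $W$ over a finite Galois extension $K'$ of $K$. This gives an indecomposable $A\otimes K'$-module $G'$ that is isomorphic to all its Galois conjugates. If $G$ is an indecomposable summand of $G'$ over $A\otimes K$, then $G\otimes_KK'\cong G'^m$ for some $m$. The division algebra $\End_{A\otimes K}(G)/\rad$ is commutative by Tsen's theorem, so $m=1$. Thus $G$ provides the section. By (\ref{eq:jump}), such a section over a smooth affine curve is an almost Schur family. Its fibres are pairwise non-isomorphic, and it satisfies (i).

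Among these families there is one with $\tau\cE_p\not\cong\cE_p$ for infinitely many $p$. Otherwise each $\overline W$ would be a point or a curve, the sections would be tubular after removing finitely many points, and $d$ would be good. For such a $p$, let $\xi\neq0$ be a Kodaira--Spencer class. By (F3) there is a map $\phi:\tau^{-1}\cE_p\to\cE_p$ with $\xi\phi\neq0$. It is surjective by (i) and (F1), and it is not bijective. This gives (ii).
\end{proof}

Fix this family $\cE$. Let $K$ be the function field of its base and $G$ its generic fibre. We regard $G$ as an infinite dimensional $A$-module, as in the theory of generic modules \cite{cb91}.

\begin{lemma}\label{lemma:generic}
We have $\End_A(G)=K\oplus J$, where $J$ is the ideal of maps that factor through a (possibly infinite) direct sum of copies of a finite dimensional module. This ideal is nil. Moreover, $G$ is not a direct summand of the $A$-module $\tau^{-1}G$, where $\tau^{-1}$ is taken over $A\otimes K$.
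\end{lemma}

\begin{proof}
Put $\cC:=\cC(\cE,\cE)$. Every non-invertible map $\cE_p\to\cE_q$ factors through a module $Y$ with $\dim Y<d$. By Lemma~\ref{lemma:curve} (i), both factors extend over the whole affine curve, to maps of families $\alpha:\cE\to Y$ and $\beta:Y\to\cE$. Their composite is a section $\beta\alpha$ of $\cC^\vee$. In particular $\cC$ is locally free off the diagonal. By Proposition~\ref{prop:local} (i), $\cC$ is the direct sum of the vector bundle $\ker\varepsilon$ of rank $h$ and of the torsion subsheaf. The latter is generated by a section $w$ with $\varepsilon(w)=1$.

At each point the non-invertible maps form a space of dimension $h$, so the sections $\beta\alpha$ generate $\cC^\vee$. Now apply (\ref{eq:hom}) with $V=V'=K$. It shows that $\End_A(G)$ is the direct sum of $K$ and the space of maps vanishing on $w$. That space is spanned by the maps
$$G\stackrel{\alpha}{\longrightarrow}Y\otimes K\stackrel{1\otimes u}{\longrightarrow}Y\otimes K\stackrel{\beta}{\longrightarrow}G,\qquad u\in\End_k(K),$$
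so it lies in $J$. By (F2) with $O=K$, every composite $Y\to G\to Y$ is radical, for any finite dimensional $Y$. So every composite $Y^{(I)}\to G\to Y^{(I)}$ is nilpotent, and $J$ is nil. This proves the first two assertions. It also shows that the ring homomorphism
$$\chi:\End_A(G)\to K$$
with kernel $J$ is evaluation at $w$.

Let $I^0\to I^1$ be a minimal injective copresentation of $G$ over $A\otimes K$, and let $\Lambda$ be the ring of $A$-linear endomorphisms of this complex. It maps onto $\End_A(G)$. An element of the kernel kills the socle of $I^0$, so it is nilpotent on $I^0$. Then it is nilpotent on the socle of $I^1$, and therefore on $I^1$. Thus $\Lambda$ is the sum of $K$ and a nil ideal. The inverse Nakayama functor turns $I^0\to I^1$ into a projective presentation of $\tau^{-1}G$, so $\Lambda$ also maps onto $\End_A(\tau^{-1}G)$.

Consequently $G$ and $\tau^{-1}G$ are indecomposable over $A$, and their lengths over their endomorphism rings equal their dimensions over $K$. These differ by Lemma~\ref{lemma:curve} (ii), because $\dim_K\tau^{-1}G=\dim\tau^{-1}\cE_p$ for almost all $p$.
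\end{proof}

\begin{lemma}\label{lemma:large}
A wild algebra has almost Schur families over varieties of arbitrarily large dimension.
\end{lemma}

\begin{proof}
Let $X$ be the smooth projective curve with function field $K$. Since $A$ is finite dimensional, any coherent subsheaf of the constant sheaf $G$ generates an $A$-stable coherent subsheaf. So $\cE$ extends to a family over $X$. Fix a point $\infty\in X$, write $\cF(n)$ for the twist of a sheaf $\cF$ by $n\infty$, and put $Y_n:=\Gamma\cE(n)\subset G$.

\medskip\noindent{\it Step 1.} Let $\cF$ be a coherent sheaf on $X$ with an $A$-action and generic fibre $\cF_K$, and let $H$ be an $A\otimes K$-module of finite dimension over $K$. We claim that there is an effective divisor $\Delta$ on $X$ with the following property. For $n\gg0$, every $A$-linear map $f:\Gamma\cF(n)\to H$ is the sum of a map that factors through $\Gamma\cF(n)\to\cF_K$ and a map that factors through the restriction $\Gamma\cF(n)\to\Gamma(\cF(n)|_\Delta)\cong\Gamma(\cF|_\Delta)$.

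Let $H^\vee$ be the $K$-dual of $H$. For any $A$-module $Y$, the maps $Y\to H$ are the $K$-linear forms on $H^\vee\otimes_AY$. Now $\cG:=H^\vee\otimes_A\cF$ is a coherent sheaf on the curve $X_K$. By Serre vanishing, $H^\vee\otimes_A\Gamma(\cF\otimes\mathcal L)=\Gamma(\cG\otimes\mathcal L)$ for all line bundles $\mathcal L$ on $X$ of large degree. The sections that vanish in $H^\vee\otimes_A\cF_K$ are those supported at points of $X(k)$. Choose $\Delta$ so that its ideal annihilates the torsion of $\cG$ at these points. Then the composite of $f$ with $\Gamma\cF(n\infty-\Delta)\to\Gamma\cF(n)$ is induced by a map $f_0:\cF_K\to H$. So $f-f_0$ factors through the cokernel of $\Gamma\cF(n\infty-\Delta)\to\Gamma\cF(n)$, which is $\Gamma(\cF(n)|_\Delta)$ for $n\gg0$.

\medskip\noindent{\it Step 2.} The element $w$ is a section of $G^\vee\otimes_A\cE$ supported at the diagonal point of $X_K$. For all divisors $\Delta'$ on $X$ of large degree it therefore gives elements of $G^\vee\otimes_A\Gamma\cE(\Delta')$, compatible with inclusions. Evaluation at them extends $\chi$ to the maps $\Gamma\cE(\Delta')\to G$, compatibly with restriction.

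In particular, for fixed $\Delta$ and $n\gg0$, $\chi$ vanishes on the maps $Y_n\to G$ that factor through the restriction to $\Delta$. So Step 1 with $\cF=\cE$ has two consequences for $n\gg0$. First,
\begin{equation}\label{eq:mult}
\chi(\varphi f)=\chi(\varphi)\chi(f)\qquad\mbox{for }\varphi\in\End_A(G),\ f:Y_n\to G.
\end{equation}
Second, if a given $H$ does not have $G$ as a direct summand over $A$, then $\chi$ vanishes on all maps $Y_n\to G$ that factor through $H$. By Lemma~\ref{lemma:generic} this applies to $\tau^{-1}G$. It also applies to $Q\otimes K$ for any given module $Q$, and hence to $Q$.

Apply the inverse Nakayama functor to the standard injective copresentation $\Hom_k(A,Y)\to\Hom_k(A\otimes A,Y)$ of a module $Y$, and take the cokernel. This is a right exact functor of $Y$. So there is a finite dimensional bimodule $T$ such that $T\otimes_AY$ is the direct sum of $\tau^{-1}Y$ and a projective module, and likewise over $A\otimes K$. Put $\cF:=T\otimes_A\cE$. For $m\gg0$ we have $T\otimes_AY_m=\Gamma\cF(m)$. By Step 1, every map from this module to $G$ is a sum of maps through $\cF_K$ and through one module independent of $m$.

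Now choose $n\gg0$ and $m>n$, and set
$$Y:=Y_n,\qquad Y':=Y_m,\qquad W:=T\otimes_AY',\qquad P:=\Gamma(\cE|_\Delta),$$
where $\Delta$ is given by Step 1 for $\cE$ and $G$. Besides (\ref{eq:mult}) we have obtained:
\begin{itemize}
\item[($\ast$)] $\chi$ vanishes on every map $Y\to G$ that factors through $W$, through $P$, or through an injective module.
\item[($\ast\ast$)] For $l\geq n$, every map $Y_l\to G$ is the sum of the restriction of some $\varphi\in\End_A(G)$ and a map that factors through $P$.
\end{itemize}

\medskip\noindent{\it Step 3.} Put $L:=\chi(\Hom_A(Y,Y'))\subset K$. This finite dimensional $k$-space contains all functions whose only pole is at $\infty$ and has order at most $m-n$. So we can make $\dim L$ as large as we like, and we assume $\dim L\geq3$. By ($\ast$) and (F3), each $\eta\in L^*$ defines, through the linear form $\eta\circ\chi$, an extension
$$0\to Y\stackrel{\iota}{\longrightarrow}E_\eta\to W\to0.$$
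The $E_\eta$ form a family over $L^*$. By naturality, for any module $Q$,
\begin{equation}\label{eq:extend}
f:Y\to Q\mbox{ extends to }E_\eta\iff\eta(\chi(gf))=0\mbox{ for all }g:Q\to Y'.
\end{equation}
We apply this criterion three times.

Every map $Y\to P$ extends to $E_\eta$, by ($\ast$).

The inclusion $Y\subset Y_l$ extends to $E_\eta$ if $\dim Y_l>\dim Y'+\dim P$. Indeed, for $g:Y_l\to Y'$ the endomorphism $\varphi$ in ($\ast\ast$) is not injective, so $\chi(g|_Y)=\chi(\varphi)=0$. Let $j:E_\eta\to G$ be the resulting extension of the inclusion $Y\subset G$.

A map $u:Y\to Y'$ extends to $E_\eta$ if and only if $\eta(\chi(u))=0$. Indeed, for $g\in\End_A(Y')$ and $\varphi$ as in ($\ast\ast$) we have $\chi(gu)=\chi(\varphi)\chi(u)$ for all $u$. Hence $\chi(\varphi)L\subseteq L$, which forces $\chi(\varphi)\in k$. It follows that
\begin{equation}\label{eq:kernel}
\{\chi(g\iota)\mid g:E_\eta\to Y'\}=\ker\eta.
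\end{equation}

\medskip\noindent{\it Step 4.} Take $g:E_\eta\to Y'$, and decompose $g\iota$ by ($\ast\ast$). Since maps $Y\to P$ extend to $E_\eta$, we can write $g=\varphi j+g_1+g_2$, where $g_1$ factors through $P$ and $g_2$ factors through $W$. By ($\ast$) and (\ref{eq:mult}),
\begin{equation}\label{eq:product}
\chi(gf)=\chi(g\iota)\,\chi(jf)\qquad\mbox{for all }f:Y\to E_\eta.
\end{equation}
Together with (\ref{eq:kernel}) this gives $\chi(jf)\cdot\ker\eta\subseteq L$.

The linear system $L$ maps $X$ to the projective space of lines in $L^*$, which has dimension at least two. Suppose that $\eta\neq0$ and that the line $k\eta$ is not in the image. Then at each point of $X$, the least order of a function in $\ker\eta$ equals the least order of a function in $L$. So $\chi(jf)$ has no poles and lies in $k$. Also $\chi(j\iota)=1$. By (\ref{eq:extend}), (\ref{eq:kernel}) and (\ref{eq:product}) we conclude that every $f:Y\to E_\eta$ extends to $E_\eta$, whereas for $\xi\notin k\eta$ the maps $f$ that extend to $E_\xi$ form a hyperplane not containing $\iota$. Thus
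$$[E_\xi,E_\eta]=[W,E_\eta]+[Y,E_\eta]-\begin{cases}0&\mbox{if }\xi=\eta,\\1&\mbox{if }\xi\notin k\eta.\end{cases}$$

The Kodaira--Spencer class at $\eta$ in a direction $\xi\notin k\eta$ is non-zero. Indeed, its middle term is the extension of $W^2$ by $Y^2$ with class $\left(\begin{smallmatrix}\eta&\xi\\0&\eta\end{smallmatrix}\right)$. A retraction onto $E_\eta$ would restrict to a map $(\iota,f):Y^2\to E_\eta$ with $\iota\xi+f\eta=0$ in $\Ext^1(W,E_\eta)$. But we have just seen that $f\eta=0$ and $\iota\xi\neq0$.

So (a) and (b) hold over a dense open subset $S$ of an affine hyperplane in $L^*$ that misses the origin. Split off a maximal summand $Z\otimes k(S)$ from the generic fibre. After shrinking $S$ we have $E_\eta=Z\oplus E'_\eta$, with $[Z,E'_\eta]$ and $[E'_\eta,Z]$ constant. The $E'_\eta$ form an almost Schur family, and $\dim S=\dim L-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
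By Lemma~\ref{lemma:large} there is an almost Schur family over a variety $S$ whose dimension $r$ is so large that $B$ has generators $b_1=1,b_2,\ldots,b_r$. We use the notation of Proposition~\ref{prop:local}. Let $x_1,\ldots,x_r$ generate $\fm$. For a $B$-module $U$, let $\overline U:=U\oplus U$ be the $O/\fm^2$-module on which $x_i$ acts by $\left(\begin{smallmatrix}0&0\\b_i&0\end{smallmatrix}\right)$. Put
$$\Phi U:=F\overline U,\qquad C:=F(O/\fm)\oplus F(O/\fm^4).$$
The $O$-linear maps $\overline U\to\overline{U'}$ are the matrices $\left(\begin{smallmatrix}f&0\\g&f\end{smallmatrix}\right)$ with $f\in\Hom_B(U,U')$ and $g\in\Hom_k(U,U')$. Those with $f=0$ are exactly the maps through semisimple modules. Their images under $F$, together with $\cJ(\overline U,\overline{U'})$, span a complement of $\Phi\Hom_B(U,U')$. It consists of radical maps and has dimension $(4h+1)\dim U\dim U'$.

The maps in $\cJ$ lift along a surjection from a free $O/\fm^4$-module onto $\overline{U'}$. So the complement lies in $\Hom_A(\Phi U,\Phi U')_C$. The reverse inclusion holds because $\cJ$ is an ideal and every $O$-linear composite $\overline U\to O/\fm^4\to\overline{U'}$ is zero.
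\end{proof}

\begin{corollary}\label{cor:singularities}
If a type of singularity occurs over some finite dimensional algebra, then it occurs over every wild algebra.
\end{corollary}

\begin{proof}
An exact functor $\Phi$ between the module categories of finite dimensional algebras is {\it hom-controlled} if $[\Phi U,\Phi U']-[U,U']$ is given by a bilinear form on the Grothendieck group. Zwara \cite{zwara-smooth} proved that for such a functor and $N\in\corb_M$, the module $\Phi N$ lies in $\corb_{\Phi M}$, and $(\corb_{\Phi M},\Phi N)$ has the same type of singularity as $(\corb_M,N)$. The functor in Theorem~\ref{thm:embedding} is hom-controlled.
\end{proof}

Denote by $L_5$ the type of singularity at the origin of the union of the coordinate axes in $k^5$.

\begin{example}\label{ex:axes}
{\rm We show that $L_5$ occurs over some algebra. Let $\Lambda:=k[x,y]/I$, where $I:=(x^5,y^5+x^4y)+(x,y)^6$. Take a monomial basis $m_0=1$, $m_1=x$, $m_2=y$, $m_3,\ldots,m_n$ of $\Lambda$, with dual basis $f_0,\ldots,f_n$. Consider the quiver with $n$ arrows from a vertex $0$ to a vertex $1$, and with two loops $x,y$ at $1$ subject to the relations of $\Lambda$. Let $M$ have $k$ at $0$ and $\Lambda^*$ at $1$, the $i$th arrow sending $1$ to $f_i$.

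The open part of $\corb_M$ where the $n$ arrows give independent vectors is a locally trivial bundle over the variety of independent $n$-tuples. Its fibre $Z$ is the closure of the set of pairs of matrices of $x,y$ in the bases $(s^{-1}\psi,f_1,\ldots,f_n)$, where $s\neq0$ and $\psi=f_0+\sum_{i\geq1}\psi_if_i$. In such a basis $f\in\Lambda^*$ has the coordinates $sf(1)$ and $f(m_i)-f(1)\psi_i$. Hence $k[Z]$ is generated by $s$, the $\psi_i$, and the elements
$$\bigl(\psi(xm_i)-\psi_1\psi_i\bigr)/s,\qquad\bigl(\psi(ym_i)-\psi_2\psi_i\bigr)/s.$$
The numerators express that $\psi$ is multiplicative. So, writing $x,y$ for $\psi_1,\psi_2$, they generate the same ideal as $I$ and the $\psi_i-m_i(x,y)$. Thus $k[Z]$ is a polynomial ring over $k[x,y,s,I/s]$, in the variables $(\psi_i-m_i)/s$ with $i\geq3$.

Put $v:=y/x$ and invert $z:=x^5/s$. Then $k[x,y,s,I/s]$ becomes
$$k[z^{\pm1}]\otimes\bigl(k[v^5+v]+xk[x,v]\bigr).$$
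The second factor describes the plane with the line $x=0$ pinched along the map $v\mapsto v^5+v$, which is separable of degree five in every characteristic. At a general point of the pinched line the singularity is $L_5$.}
\end{example}

\begin{remark}
{\rm Lemma~\ref{lemma:curve} implies that a wild algebra has, in some dimension, infinitely many indecomposables that are not fixed by $\tau$. This converse of a theorem of Crawley-Boevey is known; see Theorem 1.2 in \cite{ccwx} and the earlier work cited there. We needed the more precise statement in order to obtain Lemma~\ref{lemma:generic}.}
\end{remark}


\section{Orbit closure characterization of representation-finite algebras}\label{sec:finite}

\begin{theorem}\label{thm:finite}
The following are equivalent for a finite dimensional algebra $A$:
\begin{itemize}
\item[(1)] The variety $\corb_M$ is unibranch for every $A$-module $M$.
\item[(2)] The algebra $A$ is representation-finite.
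\end{itemize}
\end{theorem}

\begin{proof}
$(2)\implies(1)$ is Corollary 1.3 in \cite{zwara-unibranch}.

$(1)\implies(2)$: (The module $M$ below is modelled on the example in \cite{zwara-kronecker}.) Suppose that $A$ is representation-infinite. By the second Brauer--Thrall theorem \cite{bautista}, \cite{bongartz85}, it has infinitely many indecomposables of some dimension. Whether $A$ is tame or wild, we get a family $\cE$ over an open subset of the line whose fibres fall into infinitely many isomorphism classes. Extend it to $\PP^1$ as in Lemma~\ref{lemma:large}. For every $\mu$, the sheaf $\cC(\cE,\cE_\mu)$ has torsion at $\mu$. Otherwise the identity of $\cE_\mu$ would extend, and almost all fibres would be isomorphic.

Put $P_n:=\Gamma\cE(n)$ and $I_n:=(\Gamma\cE^\vee(n))^*$. For $n\gg0$ and all $\lambda,\mu\in\PP^1$ there are exact sequences
\begin{equation}\label{eq:PI}
0\to P_n\to P_{n+1}\to\cE_\lambda\to0,\qquad0\to\cE_\mu\to I_{n+1}\to I_n\to0.
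\end{equation}
Fix a large $n$ and then a general pair $(\lambda,\mu)\in k^2$, and set
$$M:=P_{n+1}\oplus I_{n+1},\qquad N:=P_n\oplus I_n\oplus\cE_\lambda\oplus\cE_\mu.$$
The sequences (\ref{eq:PI}) give a degeneration of $M$ to $N$, and interchanging $\lambda$ and $\mu$ gives a second one. We shall show that they lie on different branches of $\corb_M$.

For a module $Y$, let $\cH(Y):=\cC(\cE,Y)^\vee$ be the sheaf of homomorphisms from $\cE$ to the constant family $Y$. Put $\cC:=\cC(\cE,\cE)$, and let $p$ be the first projection of $\PP^1\times\PP^1$. We have $\cH(P_n)=p_*\cC^\vee(0,n)$, and $\cC^\vee$ restricts to $\cH(\cE_\lambda)$ on $\PP^1\times\{\lambda\}$ since $\lambda$ is general. So by Serre vanishing,
$$0\to\cH(P_n)\to\cH(P_{n+1})\to\cH(\cE_\lambda)\to0$$
is exact. Similarly $\cC(\cE,I_n)=p_*\cC(0,n)$, and
$$0\to\cC(\cE,I_n)\to\cC(\cE,I_{n+1})\to\cC(\cE,\cE_\mu)\to0$$
is exact. Here the middle term is locally free at $\lambda$ and $\mu$. The last term is locally free at $\lambda$ and has torsion at $\mu$. Dualizing, we see that the cokernel of $\cH(I_{n+1})\to\cH(I_n)$ has finite length, and that its support contains $\mu$ but not $\lambda$. In particular, $\cH(M)$ and $\cH(N)$ have the same rank.

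Trivialize $\cE$ over $k[t]$. For $Y\in\corb_M$, the $k[t]$-module $\cH(Y)$ is the kernel of a matrix $\Theta_Y$ over $k[t]$, whose entries have bounded degree and depend regularly on $Y$. Let $w_Y$ be the exterior product of a basis of this kernel. It is a vector of polynomials, defined up to a scalar. The map $Y\mapsto[w_Y]$ is an equivariant morphism from $\orb_M$ to a projective space. Let $\tilde Z$ be the closure of its graph, so that $\tilde Z\to\corb_M$ is proper and birational.

Let $\rho$ be the common rank of $\Theta_M$ and $\Theta_N$. Identify complementary exterior powers in the usual way. For $Y\in\orb_M$, every row of $\bigwedge^\rho\Theta_Y$ is then the product of $w_Y$ and a polynomial of bounded degree. This is a closed condition on the pair $(Y,[w])$, so it holds on $\tilde Z$. Since $\bigwedge^\rho\Theta_N$ has a non-zero row, the fibre of $\tilde Z$ over $N$ is finite.

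Along the degeneration given by (\ref{eq:PI}), $[w_Y]$ tends to $[gw_N]$, where $g\in k[t]$ is the determinant of the inclusion of the image of $\cH(I_{n+1})$ into $\cH(I_n)$. Thus $g(\mu)=0$ and $g(\lambda)\neq0$. For the second degeneration the roles of $\lambda$ and $\mu$ are reversed. So the fibre over $N$ is finite and has at least two points. By Zariski's connectedness theorem, $\corb_M$ is not unibranch at $N$.
\end{proof}


\section{Orbit closure characterization of tame algebras}\label{sec:tame}

\begin{theorem}\label{thm:main}
The following are equivalent for a finite dimensional algebra $A$:
\begin{itemize}
\item[(1)] The algebra $A$ is tame.
\item[(2)] The singularity $L_5$ does not occur over $A$.
\item[(3)] Some type of singularity occurs over another finite dimensional algebra, but not over $A$.
\end{itemize}
\end{theorem}

We make two preparations. Let $W\subseteq\modv(A,d)$ be closed, irreducible and $\gl_d$-stable, and let $N\in W$. The tangent cone of $W$ at $N$, taken modulo the tangent space of $\orb_N$, is an $\Aut N$-stable cone $\Cone(W,N)\subseteq\Ext^1(N,N)$ of dimension $\dim W-\dim\orb_N$. For $\xi,\xi'\in\Cone(\corb_M,N)$, and with $\phi$ ranging over $\End N$, we have
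\begin{align}
\rk(\phi\mapsto\xi\phi-\phi\xi')&\leq[N,N]-[M,M],\label{eq:rank2}\\
\rk(\phi\mapsto\xi\phi)&\leq[N,N]-[N,M].\label{eq:rank1}
\end{align}
Indeed, choose arcs $N+s^e\xi+\cdots$ and $N+s^e\xi'+\cdots$ in $\corb_M$. The homomorphisms over $k[[s]]$ from the second to the first reduce modulo $s$ to a space of dimension at least $[M,M]$. Comparing coefficients of $s^e$ shows that $\xi\phi=\phi\xi'$ on this space. For (\ref{eq:rank1}) take the second arc to be constant.

Now let $A$ be tame. Finitely many products of curves and points parametrize all modules of dimension $d$. So the general module in $W$ is $N=U_1\oplus\cdots\oplus U_q$, where each $U_i$ is indecomposable and is either fixed or {\it moving}. The latter means that it is the general member of a non-constant family over a curve. (The parameters of different summands may be related.) By Crawley-Boevey's theorem \cite{cb88}, almost all indecomposables of any given dimension over a tame algebra are fixed by $\tau$. Hence $\tau U_i\cong U_i$ for moving $U_i$.

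Let $r$ be the number of moving summands, and let $(N,N')$ be a general point of $W\times W$. Then
\begin{equation}\label{eq:tame}
\dim W-\dim\orb_N\leq r\leq[N,N]-[N,N'].
\end{equation}
The first inequality is clear. For the second, $[U_i,U_j]\geq[U_i,U'_j]$ by semicontinuity. This inequality is strict if $i=j$ and $U_i$ is moving, since otherwise the identity would extend (compare \cite{gls}).

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Example~\ref{ex:axes} gives $(2)\implies(3)$. Corollary~\ref{cor:singularities} and Drozd's theorem give $(3)\implies(1)$.

$(1)\implies(2)$: Suppose that $A$ is tame and that $Z:=\corb_M\subseteq\modv(A,d)$ has a singularity $L_5$. Then the singular locus of $Z$ has a component $D$ of codimension one, at whose general points the singularity is $L_5$. Take a general $N=U_1\oplus\cdots\oplus U_q$ in $D$, with $r$ moving summands. None of these is a summand of $M$. Put $t:=[M,M]$ and $c:=\dim D-\dim\orb_N$. Then
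$$[N,N]=t+c+1,\qquad c\leq r.$$
An orbit closure is smooth along any orbit of codimension one \cite{zwara-codim}. So $c\geq1$, and we may assume that $U_1$ is moving.

Let $H\subseteq\Aut N$ be the torus scaling the summands $U_i$. In the ambient space of tuples of matrices choose an $H$-stable complement $\Sigma$ to the tangent space of $\orb_N$, and put $S:=Z\cap(N+\Sigma)$. This is a transversal slice, that is, $\gl_d\times S\to Z$ is smooth at $(1,N)$. Thus $S$ has five smooth branches at $N$, meeting along the smooth $c$-dimensional germ $D\cap S$. Its tangent space $T\subseteq\Ext^1(N,N)$ has dimension $c+5$ and is spanned by $\Cone(Z,N)$.

The orbits in $D$ near $N$ all have the same dimension, so they meet the germ of $S$ in isolated points. Therefore $H$ fixes the germ $D\cap S$ pointwise. Choose $c$ linear forms on $\Sigma$ that are $H$-invariant and give local coordinates on $D\cap S$. They cut the five branches in smooth $H$-stable curve germs $C_1,\ldots,C_5$, which lie in $\orb_M$ except for the point $N$. The tangent vectors $\xi_1,\ldots,\xi_5\in T$ of these germs are linearly independent weight vectors for $H$.

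\medskip\noindent{\it Case 1: all five weights are non-zero.} The non-zero weights of $H$ on $\Sigma$ are differences of two coordinate characters, and none is a positive multiple of another. So $C_b$ lies on a line in a weight space. This means that $\xi_b\in\Ext^1(U_i,U_j)$ for some $i\neq j$, and that $M$ is the direct sum of the middle term of $\xi_b$ and the remaining $U_l$. Hence every moving summand is one of $U_i,U_j$, and $c\leq r\leq2$.

After renumbering, and passing to the opposite algebra if necessary, we have $\xi_1,\xi_2,\xi_3\in\Ext^1(U_1,N_1)$, where $N_1:=U_2\oplus\cdots\oplus U_q$. Let $b\in\{1,2\}$. The map $\phi\mapsto\xi_3\phi-\phi\xi_b$ sends the projections onto $U_1$ and $N_1$ to $\xi_3$ and $-\xi_b$. So by (\ref{eq:rank2}), the map
$$\Hom(N_1,U_1)\to\Ext^1(N_1,N_1)\oplus\Ext^1(U_1,U_1),\qquad\phi\mapsto(\xi_3\phi,\phi\xi_b),$$
has rank at most $c-1$. Its second component is non-zero by (F3). Thus $c=r=2$, and the rank is one.

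If $U_2$ is the other moving summand, then $\xi_3\in\Ext^1(U_1,U_2)$, and the first component is also non-zero by (F3). Consequently $\phi\mapsto\phi\xi_1$ and $\phi\mapsto\phi\xi_2$ have the same kernel as $\phi\mapsto\xi_3\phi$, and this kernel is a hyperplane. Both maps have the line of almost split sequences as their image. So a non-trivial linear combination $\xi$ of $\xi_1,\xi_2$ satisfies $\phi\xi=0$ for all $\phi$. This contradicts (F3).

\medskip\noindent{\it Case 2: some $\xi_b$ has weight zero.} Then $H$ fixes $C_b$ pointwise, so $C_b$ consists of block diagonal matrices. Hence $M=M_1\oplus\cdots\oplus M_q$ with $U_i\in\corb_{M_i}$.

Let $U_i$ be moving. Since $N$ is general and $M$ has only finitely many summands up to isomorphism, the whole family of $U_i$ lies in $\corb_{M_i}$. So $\Cone(\corb_{M_i},U_i)$ has dimension at least two. By (F3) it contains a class that is not annihilated by $\rad\End U_i$, and (\ref{eq:rank1}) yields $[U_i,U_i]-[U_i,M_i]\geq2$. As $[U_i,U_j]\geq[U_i,M_j]$ for all $i,j$, we get
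$$c+1=[N,N]-t\geq[N,N]-[N,M]\geq2r\geq2c.$$
Since $c\geq1$, equality holds throughout. Together with the dual argument, this gives
$$c=r=1,\qquad[N,M]=[M,N]=t,\qquad[N,N]=t+2,$$
and also $[U_i,N]=[U_i,M]$ and $[N,U_i]=[M,U_i]$ for $i\neq1$. By (F1), the six-dimensional space $T$ therefore lies in $\Ext^1(U_1,U_1)$.

Let $\cE$ be the tautological family over $Z$, and put $\cC:=\cC(\cE,\cE)$. We claim that for general $(N,N')\in D\times D$, and for all $k[Z]$-modules $V,V'$ of finite length supported at $N$ and $N'$ respectively,
\begin{equation}\label{eq:lower}
[\cE\otimes V,\cE\otimes V']\geq t\dim V\dim V'.
\end{equation}
Let $O$ be the local ring of $Z$ along $D$, and $R$ the local ring of $Z\times Z$ along $D\times D$. The ring $R$ has dimension and depth two, because $f\otimes1$, $1\otimes f$ is a regular sequence for any non-zero non-unit $f\in O$. Identify the generic fibre of $\cE$ with $M\otimes k(Z)$, and let $\omega$ be a basis of $\det\cC(M,M)$. The $O$-modules $\cC(\cE,M)$ and $\cC(M,\cE)$ are free of rank $t$. So their determinants are generated by $u\omega$ and $u'\omega$ for some $u,u'\in k(Z)^\times$.

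The punctured spectrum of $R$ is covered by two open sets, on each of which one of the two coordinates is the generic point of $Z$. On them $\cC$ is pulled back from $\cC(\cE,M)$ and from $\cC(M,\cE)$, respectively. Hence $\cC$ is locally free of rank $t$ on the punctured spectrum, and $(u\otimes u')\omega$ trivializes its determinant there. By (\ref{eq:tame}) we have $[N,N']\leq t+1$, so $\cC\otimes R=R^{t+1}/\cK$ for some $\cK$. On the punctured spectrum $\cK$ is a trivial line bundle. Since $R$ has depth two, a generator extends to a vector $w\in R^{t+1}$, and $\cK\subseteq Rw$. So near a general point of $D\times D$, the sheaf $\cC$ has a quotient with $t+1$ generators and one relation. Now (\ref{eq:lower}) follows from (\ref{eq:hom}).

A $3\times2$ matrix $\Xi$ of tangent vectors to $Z$ at $N$ defines an extension $0\to N^3\to E\to N^2\to0$. Here $E=\cE\otimes V$, where $f\in k[Z]$ acts on $V=k^3\oplus k^2$ by $\left(\begin{smallmatrix}f(N)&df(\Xi)\\0&f(N)\end{smallmatrix}\right)$. Let $W\subseteq\modv(A,5d)$ be the closure of the union of the orbits of these modules $E$, for all $\Xi$ and all general $N\in D$. It is irreducible, since the tangent spaces of $Z$ form a vector bundle over a dense open subset of $D$. By (\ref{eq:tame}) and (\ref{eq:lower}), $\dim W\leq25d^2-25t$. Therefore
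\begin{equation}\label{eq:fifty}
\dim\Cone(W,N^5)\leq25([N,N]-t)=50.
\end{equation}

On the other hand, this cone contains the space $T^{3\times2}$ as its upper right block, and it is stable under $\Aut(N^5)$. Put $\Lambda:=\End U_1$, and let $\alpha\in\Ext^1(U_1,U_1)$ be almost split. By (\ref{eq:rank1}), $\dim\xi\Lambda\leq2$ for $\xi\in\Cone(Z,N)$. So (F3) shows that $T\cdot\rad\Lambda\subseteq k\alpha$, and that only multiples of $\alpha$ are annihilated by $\rad\Lambda$.

Choose $\Xi\in T^{3\times2}$ whose rows are linearly independent modulo $\alpha$, and whose columns are too. The map $\Lambda^2\to\Ext^1(U_1,U_1)^3$ given by $\Xi$ sends $\rad\Lambda\oplus\rad\Lambda$ onto $(k\alpha)^3$, and is injective on $k^2$ modulo this image. Its rank is therefore $5$. So $\phi\mapsto\Xi\phi$ has rank $15$ on $\Lambda^{2\times3}$. Up to sign, $\Xi\phi$ is the upper left block of the commutator of $\Xi$ with $\phi$, where $\phi$ is placed in the lower left block of $\End(N^5)$. Thus the differential of the action map
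$$\Aut(N^5)\times T^{3\times2}\to\Cone(W,N^5)$$
has rank at least $36+15=51$ at $(1,\Xi)$. As the source is smooth and irreducible, the image has dimension at least $51$. This contradicts (\ref{eq:fifty}).
\end{proof}

\begin{remark}
{\rm Theorems~\ref{thm:finite} and \ref{thm:main} show that the set of types of singularities occurring over $A$ determines whether $A$ is representation-finite, tame of infinite type, or wild. By Corollary~\ref{cor:singularities} this set is the same for all wild algebras. We make no claim that five is the least number of axes for which Theorem~\ref{thm:main} holds.}
\end{remark}


\end{document}
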